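\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}

\newcommand{\OO}{\widetilde{O}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ecc}{\operatorname{ecc}}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\cL}{\mathcal{L}}

\title{Faster Diameter Algorithms for Disk Graphs\\ and Graphs of Bounded VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the diameter and all eccentricities of the intersection graph of $n$ disks of
arbitrary radii in $\OO(n^{7/4})$ expected time. Chan, Chang, Gao, Kisfaludi-Bak, Le, and Zheng
[FOCS 2025] asked whether any truly subquadratic algorithm exists for this class. We also improve
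every bound in their main theorem:
\begin{enumerate}
\item Unit-disk graphs take $\OO(n^{7/4})$ time, down from $n^{2-1/18+o(1)}$.
\item Intersection graphs of axis-aligned squares take $\OO(n^{7/4})$ time, down from
$\OO(n^{2-1/12})$, or $n^{2-1/8+o(1)}$ for unit squares.
\item Graphs with $m$ edges and distance VC-dimension $d$ take $\OO(mn^{1-1/d})$ time, down from
$\OO(mn^{1-1/(2d)})$. This is the bound previously known for constant diameter, and it now holds
for every diameter.
\end{enumerate}
Along the way we prove that the balls of a disk graph have a cubic shatter function, one degree
below what their VC-dimension guarantees.
\end{abstract}

\section{Introduction}

The diameter of an unweighted graph with $n$ vertices and $m$ edges can be found with $n$
breadth-first searches. Under the Strong Exponential Time Hypothesis, no algorithm is polynomially
faster on general sparse graphs~\cite{RV13}. One therefore asks which graph classes admit a
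\emph{truly subquadratic} running time $O(n^{2-\varepsilon})$, and how large $\varepsilon$ can be.

Cabello~\cite{Cab19} gave the first such algorithm for planar graphs, where the current
bound\footnote{The notation $\OO(\cdot)$ suppresses factors polylogarithmic in $n$. The
VC-dimension and the excluded minor are fixed.} is $\OO(n^{3/2})$, due to Zheng and
Prigan~\cite{ZP26}. Ducoffe, Habib, and Viennot~\cite{DHV22} reached minor-free graphs through the
VC-dimension $d$ of the family of balls; see also~\cite{LW24}. Duraj, Konieczny, and
Pot\k{e}pa~\cite{DKP24} refined this method to $\OO(Dmn^{1-1/d})$ time, where $D$ is the diameter.
Chan, Chang, Gao, Kisfaludi-Bak, Le, and Zheng~\cite{CCG25} removed the factor $D$ with a
low-diameter decomposition. This cost them half of the saving in the exponent: their bound is
$\OO(mn^{1-1/(2d)})$.

A geometric intersection graph is given by its $n$ objects and may have $\Theta(n^2)$ edges. For
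several kinds of objects, quadratic time is conditionally necessary~\cite{BKK22}. Chan et
al.~\cite{CCG25} obtained truly subquadratic algorithms for unit disks and for axis-aligned
squares, and left disks of arbitrary radii open. Later work gave faster algorithms for unit squares
of constant diameter and unit disks of diameter two~\cite{CCG26}, and an almost exact algorithm for
pseudo-disks~\cite{BJL26}. The last paper again lists the exact problem for disks as open.

\begin{question}\label{q}
Can the diameter of a disk graph be computed in truly subquadratic time? For VC-dimension $d$, can
the bound $\OO(mn^{1-1/d})$ be attained regardless of the diameter?
\end{question}

\subsection{Main Results on Diameter}

We answer both parts of Question~\ref{q} positively. Table~\ref{tab} compares the bounds with
earlier ones.

\begin{theorem}\label{thm:main}
Let $G$ be a connected, unweighted, undirected graph with $n$ vertices. Las Vegas algorithms compute
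the diameter of $G$ in expected time
\begin{itemize}
\item $\OO(n^{7/4})$ if $G$ is given as the intersection graph of disks of arbitrary radii;
\item $\OO(n^{7/4})$ if $G$ is given as the intersection graph of axis-aligned squares of arbitrary
sizes;
\item $\OO(mn^{1-1/d})$ if $G$ has $m$ edges and distance VC-dimension at most $d$, where $d\ge2$.
For $K_h$-minor-free graphs this is $\OO(n^{2-1/(h-1)})$.
\end{itemize}
All eccentricities can be computed within the same bounds. In the third case this requires $d$ to
bound the generalized distance VC-dimension, as $h-1$ does for $K_h$-minor-free graphs.
\end{theorem}

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{r|ll|l}
graph class & \multicolumn{2}{c|}{best previous} & new\\ \hline
VC-dimension $d$ & $\OO(\min\{Dmn^{1-1/d},\,mn^{1-1/(2d)}\})$ & \cite{DKP24,CCG25} & $\OO(mn^{1-1/d})$\\
$K_h$-minor-free & $\OO(n^{2-1/(2h-2)})$ & \cite{CCG25} & $\OO(n^{2-1/(h-1)})$\\ \hline
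unit-square & $n^{2-1/8+o(1)}$ & \cite{CCG25} & $\OO(n^{2-1/4})$\\
square & $\OO(n^{2-1/12})$ & \cite{CCG25} & $\OO(n^{2-1/4})$\\
unit-disk & $n^{2-1/18+o(1)}$ & \cite{CCG25} & $\OO(n^{2-1/4})$\\
disk & $\OO(n^2)$ & \cite{KMR20} & $\OO(n^{2-1/4})$
\end{tabular}
\caption{Running times for the exact diameter, with no restriction on its value $D$.}\label{tab}
\end{table}

\subsection{Technical Overview}

We start from the framework of Chan et al.~\cite{CCG25}. It cuts the graph into pieces of diameter
$\Delta$ and runs BFS from the $\OO(n/\Delta)$ boundary vertices. It then grows a ball around every
vertex for $O(\Delta)$ rounds, ignoring the parts of the graph that are too close to matter. The
two costs, $mn/\Delta$ and $\Delta mn^{1-1/d}$, have to be balanced.

\paragraph{Component 1: All scales at once.}
We use a decomposition for every $\Delta=2^i$. At scale $\Delta$ we grow balls for $O(\Delta)$
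rounds, but only around the $\OO(n/\Delta)$ boundary vertices of that scale. The boundary distances
that this needs were computed, from their other end, at scale $2\Delta$. Only $\OO(n)$ balls are
ever built, and nothing has to be balanced.

\paragraph{Component 2: Sharing work across radii.}
To profit from this count, balls of different radii must share work, although they are discovered
one round after another. We store sets as binary decision diagrams and cache every recursive call,
as in Bryant's algorithms~\cite{Bry86}. The shatter function bounds the number of distinct calls.

\paragraph{Component 3: Two structural lemmas for disks.}
Balls in disk graphs have VC-dimension at most four~\cite{CGL24}, which gives $O(h^4)$ traces on $h$
vertices. We prove the bound $O(h^3)$. For planar graphs, a cubic bound follows from the
shallow-cell bound of Browne and Chang~\cite{BC26}. Our proof excludes an alternating pattern, in
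the spirit of~\cite{LP19,AKP20}; the new difficulty is that shortest paths among disks can cross
without meeting. We also prove that the pairs of balls which are the only two to miss some disk
form a planar graph. Like the VC-dimension bound of~\cite{CGL24}, this uses the Hanani--Tutte
theorem.

\paragraph{Component 4: Finding the farthest ball.}
The hard step in growing many similar balls is to certify that a disk meets \emph{all} of them. We
find the farthest ball from each disk by random insertion with conflict lists, following Clarkson
and Shor~\cite{CS89}. The planarity lemma keeps the lists short. Two balls are compared through the
Voronoi diagram of their symmetric difference. Each cell is split into angular intervals that need
one comparison each, a device that Zheng and Prigan~\cite{ZP26} use for planar graphs.

\section{Preliminaries}

\subsection{Graphs and Low-diameter Decomposition}

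Throughout, $G=(V,E)$ is connected and $n\ge2$. We write $\dist$ for hop distance, $N^r[v]$ for the
ball of radius $r$, $N[v]=N^1[v]$, and $\ecc(v)=\max_u\dist(u,v)$.

\paragraph{Disks and squares.}
We work in the real RAM and treat both shapes together. A \emph{disk} $u$ is a closed ball of a
fixed norm on the plane ($L_2$ or $L_\infty$), with center $o_u$ and radius $\rho_u>0$. Put
\[
\delta_u(q)=\|q-o_u\|-\rho_u .
\]
Then $u$ meets $v$ if and only if $\delta_u(o_v)\le\rho_v$. We add $j\varepsilon$ to the $j$th
radius, for a symbolic infinitesimal $\varepsilon>0$. This preserves $G$, and for each $v$ the
values $\delta_u(o_v)$ become distinct.

A \emph{nearest-neighbor structure} maintains a set of disks under insertions and deletions, and
returns the disk minimizing $\delta_u(q)$ for a query point $q$. Each operation takes $\OO(1)$
expected amortized time, by Kaplan et al.~\cite{KMR20} for $L_2$ and by dynamic range trees for
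$L_\infty$. Repeatedly finding and deleting an unvisited neighbor implements BFS in $\OO(1)$ time
per visited vertex.

\paragraph{Decomposition.}
Given a partition of $V$ into \emph{pieces}, a \emph{boundary vertex} is one with a neighbor in
another piece. The following construction goes back to Awerbuch~\cite{Awe85}; this form is
from~\cite[Appendix~A]{CCG25}.

\begin{lemma}\label{lem:ldd}
For every $\Delta\ge1$ there is a partition with $O(n\log n/\Delta)$ boundary vertices in which any
two vertices of a piece are within distance $\Delta$. It can be computed in $O(m)$ time, and in
$\OO(n)$ expected time for disks.
\end{lemma}
\begin{proof}
Let $\eta=C\log n/\Delta$ for a large constant $C$. If $\eta>1$, use singletons. Otherwise run BFS
among the unassigned vertices from any $v$, up to the first $r\ge2$ with
$|N^r[v]|\le(1+\eta)|N^{r-2}[v]|$. Make $N^{r-1}[v]$ a piece and repeat. We have
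$r=O(\log n/\eta)$, so $r\le\Delta/2$ for large $C$. Every edge from the piece to an unassigned
vertex has both ends in $N^r[v]\setminus N^{r-2}[v]$, whose size is at most $\eta$ times that of
the piece. The searches visit at most $2n$ vertices in total and scan each adjacency list once.
\end{proof}

\subsection{VC-dimension}

A \emph{site} is a pair $a=(s_a,\omega_a)\in V\times\mathbb Z$, consisting of a \emph{root} and a
\emph{weight}. Its \emph{level function} is $\ell_a(v)=\dist(s_a,v)-\omega_a$. The \emph{trace} of
$(v,r)\in V\times\mathbb Z$ on a set $F$ of sites is
\[
\{a\in F:\ \ell_a(v)\le r\}.
\]
We say that $G$ has \emph{shatter exponent} $d$ if every set of $h$ sites has $O(h^d)$ distinct
traces.

The \emph{generalized distance VC-dimension} is the largest size of a set of sites all of whose
subsets are traces. The \emph{distance VC-dimension} is defined in the same way with all weights
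zero. By the Sauer--Shelah lemma, generalized distance VC-dimension $d$ implies shatter exponent
$d$. Distance VC-dimension $d$ gives the bound $O(h^d)$ for sites that share one weight. Every
$K_h$-minor-free graph has $O(n)$ edges and generalized distance VC-dimension at most
$h-1$~\cite{KZ25}.

\subsection{Stabbing Paths and Trie Representation}

An \emph{addressing} gives the vertices distinct bit strings of a common length $O(\log n)$. A
\emph{block} is a prefix of an address; we also regard it as the set of vertices with that prefix.
A nonempty subset of a block is stored as a node pointing to its intersections with the two child
blocks. A dictionary ensures that each pair (block, subset) is stored only once, so equality is a
pointer comparison. We call this representation of a subset of $V$ its \emph{trie}.

In $\OO(1)$ time we can test membership, or create a new trie that differs from a given one in one
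vertex. By skipping equal nodes, we can list the symmetric difference $S\sd S'$ in
$\OO(1+|S\sd S'|)$ time.

Call a family of sets \emph{$d$-bounded} if it induces $O(h^d)$ subsets on any $h$ elements. The
next lemma uses spanning paths of low crossing number~\cite{CW89}, built by sampling as
in~\cite{CCG25}.

\begin{lemma}\label{lem:transpose}
Let $d\ge2$. Suppose that a $0/1$ matrix has at most $p$ rows and $p$ columns, and that its rows
are given as tries and form a $d$-bounded family. In $\OO(p^{2-1/d})$ expected time we can:
\begin{enumerate}
\item[(a)] compute the tries of the rows restricted to any given set of columns;
\item[(b)] order the rows and list the maximal runs of ones in every column, with $\OO(p^{2-1/d})$
runs in expectation;
\item[(c)] compute the tries of the columns in any given addressing, if the columns are
$d$-bounded too.
\end{enumerate}
\end{lemma}
\begin{proof}
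Draw $s$ independent uniform columns, where $s=\Theta(p^{1/d})$ is a power of two. Sort the rows
lexicographically by these entries, in time $\OO(ps)\le\OO(p^{2-1/d})$. With probability at least
$1-1/p$, for every $h\le s$, rows that agree on the first $h$ samples differ in $O(p\log p/h)$
columns. Only $O(h^d)$ consecutive pairs of rows disagree within the first $2h$ samples. So the
expected total size of the differences between consecutive rows is
\[
O(p)+\sum_{h=1,2,4,\dots,s/2}O(h^d\cdot p\log p/h)+O(p^2\log p/s)=\OO(p^{2-1/d}).
\]
List these differences. They are the endpoints of the runs in (b). Applying them one at a time to a
trie, and ignoring the unwanted columns, gives (a). For (c), the runs allow membership tests in the
columns, so we can sort the columns in the same way. We read consecutive differences off the runs
and apply them to a trie.
\end{proof}

\section{Framework for Diameter and Eccentricities}\label{sec:framework}

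Assume that $G$ has shatter exponent $d\ge2$. We compute one table for each scale, from the
coarsest to the finest.

\paragraph{Step 1: Decompositions and estimates.}
Let $L$ be the least even integer with $2^L\ge n$. For $0\le i\le L$, let $\cL_i$ be a
decomposition as in Lemma~\ref{lem:ldd} with parameter $2^i$. We take $\cL_0$ to consist of
singletons and $\cL_L=\{V\}$. Choose a representative $c_P$ in each piece $P$, on the boundary
unless $P=V$. Let $X_i$ consist of the boundary vertices and representatives of $\cL_i$. Then
$|X_i|=\OO(n/2^i)$ and $X_0=V$.

For even $j$ and $v\in P\in\cL_j$, put $\hat e_j(v)=\ecc(c_P)$, so that $|\hat e_j-\ecc|\le2^j$. For
$i<L$, let $e_i=\hat e_j$, where $j$ is the least even integer greater than $i$. Let
$e_L=\hat e_L$. Define
\[
g_i(x,v)=\dist(x,v)-\alpha_i(x)-\beta_i(v),\qquad
(\alpha_i,\beta_i)=\begin{cases}(e_i,0)&\text{if $i$ is even,}\\ (0,e_i)&\text{if $i$ is odd.}\end{cases}
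\]
Then $g_i\le4\cdot2^i$ everywhere, and $\beta_i$ is constant on each piece of $\cL_{i+1}$.
\emph{Table $i$} consists of the tries of the $\OO(n)$ sets
\[
B_i(x,k)=\{v\in V:\ g_i(x,v)\le k\},\qquad x\in X_i,\quad -14\cdot2^i\le k\le4\cdot2^i .
\]
For even $i$ and $x\in X_i$ we have $\ecc(x)=e_i(x)+\min\{k:B_i(x,k)=V\}$, and the minimum lies in
the stored range. So table $i$ yields $\hat e_i$, which is the estimate used at the next two
scales. Table $0$ yields all eccentricities. Table $L$ is obtained from one BFS.

It remains to compute table $i$ from table $i+1$. Fix $i$ and drop it from the subscripts. Put
\[
\Delta=2^i,\qquad X=X_i,\qquad Y=X_{i+1},\qquad k_0=-18\Delta .
\]
The vertices of $X$ are the \emph{sources}. From now on, ``piece'' means a piece of $\cL_{i+1}$, so
$g(x,\cdot)$ varies by at most $2\Delta$ on a piece. A piece $P$ is \emph{inactive} for $x$ if
$g(x,c_P)\le-16\Delta$, and \emph{active} otherwise. Let $I(x)$ be the union of the pieces inactive
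for $x$.

\paragraph{Step 2: Boundary distances by transposition.}
We order the pieces as in the next lemma. The address of a vertex is the rank of its piece followed
by its rank inside the piece, each written with $\lceil\log_2n\rceil$ bits.

\begin{lemma}\label{lem:boundary}
From table $i+1$ we can compute the following in $\OO(n^{2-1/d})$ expected time:
\begin{enumerate}
\item[(a)] an order of the pieces and, for each $x\in X$, the maximal runs of inactive pieces,
whose number $R(x)$ satisfies $\mathbb E\bigl[\Delta\sum_xR(x)\bigr]=\OO(n^{2-1/d})$;
\item[(b)] the tries of $B(x,k)\cap Y$ for all $x\in X$ and $k_0\le k\le4\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $g_i(x,y)=g_{i+1}(y,x)+\theta(y)$. Here $\theta=0$ for even $i$. For odd $i$ we have
$\theta=e_{i+1}-e_i$, so $|\theta|\le8\Delta+2\Delta$. Hence, for $y\in Y$,
\begin{equation}\label{eq:row}
\{x\in X:\ g_i(x,y)\le k\}=B_{i+1}(y,k-\theta(y))\cap X .
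\end{equation}
If $k\ge k_0$, then $k-\theta(y)\ge-14\cdot2\Delta$. So $B_{i+1}(y,k-\theta(y))$ is in table $i+1$
or equals $V$.

The sets of table $i+1$ are traces on the sites $(v,\beta_{i+1}(v))$. Restrict all of them to $X$
with one application of Lemma~\ref{lem:transpose}(a), where $p=\OO(n)$. Now fix $k$ and consider
the $Y\times X$ matrix with rows~\eqref{eq:row}. Its rows are traces on the sites $(x,\alpha(x))$.
Its columns are the sets $B(x,k)\cap Y$, which are traces on the sites $(y,\beta(y))$. So
Lemma~\ref{lem:transpose} applies with $p=\OO(n/\Delta)$.

Use Lemma~\ref{lem:transpose}(b) for $k=-16\Delta$ and the rows $y=c_P$; this orders the pieces.
Then use Lemma~\ref{lem:transpose}(c) for each of the $O(\Delta)$ values of $k$. Both bounds follow
from $\Delta(n/\Delta)^{2-1/d}\le n^{2-1/d}$.
\end{proof}

\paragraph{Step 3: Growing balls.}
Define the \emph{modified balls} $S(x,k)=B(x,k)\cup I(x)$. We compute them for
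$k=k_0,\dots,4\Delta$ in turn. For $S\subseteq V$, let $\Gamma(S)$ be the set of vertices $v$ such
that $N[v]$ contains a vertex of $S$ in the piece of $v$.

\begin{lemma}\label{lem:rec}
We have $S(x,k_0)=I(x)$, and $S(x,k)=B(x,k)$ for $k\ge-14\Delta$. Moreover,
\begin{equation}\label{eq:rec}
S(x,k+1)=\Gamma(S(x,k))\ \cup\ \bigl(B(x,k+1)\cap(Y\cup\{x\})\bigr).
\end{equation}
\end{lemma}
\begin{proof}
We have $g(x,\cdot)>-18\Delta$ on active pieces and $g(x,\cdot)\le-14\Delta$ on inactive ones. This
gives the first sentence. Both sides of~\eqref{eq:rec} contain $I(x)$, so consider an active piece.
Since $\beta$ is constant on it, $g(x,\cdot)$ changes by at most one along its edges. This gives
$\supseteq$. Conversely, let $v\in B(x,k+1)$ with $v\notin Y\cup\{x\}$. The predecessor of $v$ on a
shortest path from $x$ lies in the same piece, and hence in $B(x,k)$.
\end{proof}

Thus Step 3 produces table $i$. It is implemented in Section~\ref{sec:sparse} for explicit graphs
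and in Section~\ref{sec:disks} for disks.

\paragraph{Diameter under the weaker hypothesis.}
If only the diameter $D$ is wanted, let $\hat e_j$ be the constant $\max_{y\in X_j}\ecc(y)$, which
lies in $[D-2^j,D]$. The bounds on $g$ and $\theta$ still hold, by comparing the estimates with $D$.
The constant is read from table $j$ as $e_j+\min\{k:B_j(y,k)=V\text{ for all }y\in X_j\}$. Now
$\alpha$ and $\beta$ are constants, so each set of sites used here or in Section~\ref{sec:sparse}
has a single weight. A bound on the distance VC-dimension therefore suffices.

\section{Diameter/Eccentricities in Graphs of Bounded VC-dimension}\label{sec:sparse}

\paragraph{Ball expansion.}
We use two recursive procedures on tries.
\begin{itemize}
\item $\textsc{Union}(\mu,A,A')$ returns $A\cup A'$, for subsets $A,A'$ of a block $\mu$. It
answers directly if $\mu$ is a leaf or one of the sets is empty. Otherwise it recurses on the two
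child blocks.
\item $\textsc{Grow}(\nu,A)$ returns the trie of $\Gamma(A)$, for a subset $A$ of a block $\nu$.
It answers directly if $A$ is empty or $\nu$ is a leaf; the tries of all sets $\Gamma(\{u\})$ are
precomputed in $\OO(m)$ time. Otherwise it recurses on the child blocks $\nu_1,\nu_2$ and applies
\textsc{Union} to the two results.
\end{itemize}
Every result is cached for the whole scale, so no call is executed twice.

The trie of $I(x)$ is built from its runs in $\OO(1+R(x))$ time, using precomputed nodes for full
blocks. A \emph{step} $(x,k)$ evaluates~\eqref{eq:rec}. It applies \textsc{Grow} to $S(x,k)$, takes
a final \textsc{Union} with $B(x,k+1)\cap Y$, and inserts $x$ if $g(x,x)\le k+1$.

\paragraph{Time analysis.}
There are $M=\OO(n)$ steps. An executed call takes $\OO(1)$ time and makes $O(1)$ further calls.
So it suffices to count distinct calls with nonempty arguments. Over all steps, the trace of
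$(x,k+\alpha(x))$ on a fixed set of $h$ sites takes at most
\begin{equation}\label{eq:min}
\min\{M,\,O(h^d)\}=O(h\,M^{1-1/d})
\end{equation}
values.

Each block either lies in one piece or is a union of consecutive pieces. Call it \emph{mixed} for
$x$ if it contains both an active and an inactive piece. There are $O(R(x)\log n)$ mixed blocks.
The calls are of four kinds.

\begin{enumerate}
\item \emph{\textsc{Grow} at an unmixed block $\nu$.} The argument is $\nu$ or $B(x,k)\cap\nu$. So
\eqref{eq:min} applies with $h=|\nu|$, and $\sum_\nu|\nu|=O(n\log n)$.

\item \emph{\textsc{Union} at $\mu$ on behalf of \textsc{Grow} at $\nu$, where $\mu$ or $\nu$ is
unmixed.} The arguments are $\Gamma(S(x,k)\cap\nu_j)\cap\mu$ for $j=1,2$. Let $E(\nu,\mu)$ be the
set of pairs $(u,v)\in\nu\times\mu$ that lie in a common piece and have $u\in N[v]$. This set is
nonempty, and the arguments are determined by which of these vertices $u$ lie in $S(x,k)$. Their
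pieces meet both blocks, so they are all active or all inactive. Hence \eqref{eq:min} applies with
$h=|E(\nu,\mu)|$, and $\sum_{\nu,\mu}|E(\nu,\mu)|=O(m\log^2n)$.

\item \emph{The final \textsc{Union} at an unmixed block $\mu$ with $x\notin\mu$.} A vertex $v\ne x$
lies in $B(x,k+1)$ exactly when some $u\in N[v]$ has $\dist(x,u)-\beta(v)\le k+\alpha(x)$. So both
arguments are determined by whether $\mu$ is active and by the trace on the sites $(u,\beta(v))$
with $v\in\mu$ and $u\in N[v]$. Summed over $\mu$, the number of these sites is $O(m\log n)$.

\item \emph{All other calls.} Two mixed blocks that meet a common piece both contain it, so they
are nested. Hence a step makes $O((1+R(x))\log^2n)$ other calls. By Lemma~\ref{lem:boundary}(a),
their expected total is $\OO(n^{2-1/d})$.
\end{enumerate}

Each of the $O(\log n)$ scales therefore takes $\OO(mn^{1-1/d})$ expected time.

\begin{theorem}\label{thm:sparse}
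Let $d\ge2$. All eccentricities of a graph with shatter exponent $d$, and the diameter of a graph
with distance VC-dimension at most $d$, can be computed in $\OO(mn^{1-1/d})$ expected time.
\end{theorem}

\section{Diameter/Eccentricities in Disk and Square Graphs}\label{sec:disks}

\subsection{Geometric Tools}

We need three lemmas. They are proved in Appendices~\ref{app:planar}, \ref{app:cubic},
and~\ref{app:ds}, respectively. For a site $a$ and an integer $r$, put
\[
U_a^r=\bigcup\{u\in V:\ell_a(u)\le r\},\qquad
\phi_a^r(q)=\min\{\delta_u(q):u\in V,\ \ell_a(u)\le r\},
\]
where $\min\varnothing=\infty$. A \emph{probe} is a triple $(v,r,\lambda)$ with $v\in V$,
$r\in\mathbb Z$, and a real number $\lambda\le\rho_v$, possibly negative. It \emph{misses} $a$ if
$\phi_a^r(o_v)>\lambda$. For a finite set $F$ of sites, let $H(F)$ be the graph on $F$ in which $a$
and $b$ are adjacent if some probe misses $a$, $b$, and no other site of $F$.

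\begin{lemma}\label{lem:planar}
The graph $H(F)$ is planar.
\end{lemma}

\begin{lemma}\label{lem:cubic}
Intersection graphs of disks, and of axis-aligned squares, have shatter exponent $3$.
\end{lemma}

\begin{lemma}[Comparison structure]\label{lem:compare}
Let $S^*,Q\subseteq V$, and suppose that each $v\in Q$ comes with the disk $f(v)\in S^*$ minimizing
$\delta_u(o_v)$. Call $v$ \emph{exposed} by $S\subseteq V$ if
$\delta_u(o_v)>\delta_{f(v)}(o_v)$ for all $u\in S$. After $\OO(|Q|)$ preprocessing, given the list
$S\sd S^*$, we can decide in $\OO(1+|S\sd S^*|)$ time whether $S$ exposes a member of $Q$. We can
also report and delete all exposed members in $\OO(1)$ additional time each. The bounds are
expected and amortized.
\end{lemma}

\subsection{Finding the Disks That a Ball Fails to Reach}

Fix $k$ and a reference source $x_0$. Assume that a nearest-neighbor structure for $S(x_0,k)$ is
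available, and that each source $x$ is given by the list
\[
D(x,k)=S(x,k)\sd S(x_0,k).
\]
For $v\notin Y$, define
\[
\psi_x(v)=\min\{\delta_u(o_v):u\in N[v]\cap S(x,k)\}.
\]
This value is at most $\rho_v$ or infinite. We want to find the pairs for which it is infinite.

Call $(x,v)$ \emph{regular} if $v\notin Y\cup S(x,k)$. In that case $N[v]$ lies in one active piece,
on which $S(x,k)$ agrees with a true ball. So, for every $\lambda\le\rho_v$,
\begin{equation}\label{eq:probe}
\psi_x(v)>\lambda\iff\text{the probe }(v,\,k+\beta(v),\,\lambda)\text{ misses the site }(x,\alpha(x)).
\end{equation}
We identify each source $x$ with the site $(x,\alpha(x))$.

\begin{lemma}\label{lem:farthest}
Let $J$ be a set of $p$ sources with $|D(x,k)|\le h$, where $h\ge1$. Let $Q\subseteq V$ be such
that all pairs in $J\times Q$ are regular. In $\OO(|Q|+ph)$ expected time we can find all $v\in Q$
with $\max_{x\in J}\psi_x(v)=\infty$.
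\end{lemma}
\begin{proof}
Order $J$ uniformly at random as $x_1,\dots,x_p$. Say that $x$ \emph{beats} $x'$ at $v$ if
$\psi_x(v)>\psi_{x'}(v)$. Call $x_i$ a \emph{record} for $v$ if it beats all earlier sources at
$v$. We pass each $v$ from one record to the next, using query sets $Q_i$ and conflict lists $L_i$.
Initially $Q_1=Q$, $L_1=\{2,\dots,p\}$, and all others are empty. For $i=1,\dots,p$ do the
following.
\begin{enumerate}
\item Change the nearest-neighbor structure to $S^*=S(x_i,k)$, query it at $o_v$ for each
$v\in Q_i$, and change it back. Output and discard those $v$ with $\psi_{x_i}(v)=\infty$. For the
others, $x$ beats $x_i$ at $v$ exactly when $S(x,k)$ exposes $v$. The list $S(x,k)\sd S^*$ equals
$D(x,k)\sd D(x_i,k)$ and has size at most $2h$.
\item Build a comparison structure on $Q_i$. For each $j\in L_i$ in increasing order, extract the
set $Q_{ij}$ of remaining queries at which $x_j$ beats $x_i$, and add it to $Q_j$.
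\item Build a balanced binary tree over the nonempty sets $Q_{ij}$, with a comparison structure for
the union below each node. For each $l\in L_i$, search the tree for all $j$ such that $x_l$ beats
$x_i$ somewhere on $Q_{ij}$. Necessarily $j\le l$. If $j<l$, add $l$ to $L_j$ and call $(i,j,l)$ a
\emph{transfer}.
\end{enumerate}

\emph{Correctness.} We claim that when $i$ is reached, $Q_i$ is the set of queries with record
$x_i$, and $L_i$ contains every $l>i$ such that $x_l$ beats $x_i$ somewhere on $Q_i$. If this holds
for $i$, then step 2 sends each query to its next record. A source that beats $x_j$ at
$v\in Q_{ij}$ also beats $x_i$ there, so step 3 puts it in $L_j$. The claim follows by induction.
The last record of $v$ attains the maximum, so the output is correct.

\emph{Running time.} The source $x_i$ is a record for $v$ with probability at most $1/i$, so
$\mathbb E\sum_i|Q_i|=\OO(|Q|)$. If there are $T$ transfers, then $\sum_i|L_i|\le p+T$, and the
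remaining work is $\OO(h(p+T))$. It remains to show that $\mathbb ET=\OO(p)$.

Fix $i<j<l$. Let $K$ be the set of sources outside $\{x_1,\dots,x_i\}$ that beat $x_i$ at some
query with record $x_i$. It depends only on $x_1,\dots,x_i$. If $x_l\in K$, witnessed by $v$, apply
\eqref{eq:probe} with $\lambda$ slightly below $\psi_{x_i}(v)$. This shows that $x_ix_l$ is an edge
of $H(\{x_1,\dots,x_i,x_l\})$. Given this vertex set, $\{x_i,x_l\}$ is a uniformly random pair in
it. By Lemma~\ref{lem:planar},
\[
\Pr[x_l\in K]\le 3(i+1)\Big/\binom{i+1}2=\frac6i .
\]

Next let $Z=\{x_{i+1},\dots,x_j,x_l\}$. If $(i,j,l)$ is a transfer, witnessed by $v$, then $x_j$
and $x_l$ are the only members of $Z$ that beat $x_i$ at $v$. Taking $\lambda=\psi_{x_i}(v)$ shows
that $x_jx_l$ is an edge of $H(Z)$ with both ends in $K$. There are at most $3|K\cap Z|$ such
edges. Given $x_1,\dots,x_i$ and the set $Z$, the pair $\{x_j,x_l\}$ is uniformly random in $Z$.
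Also $\mathbb E|K\cap Z|=|Z|\Pr[x_l\in K]$ by symmetry. Hence
\[
\Pr[(i,j,l)\text{ is a transfer}]\le 3|Z|\cdot\frac6i\Big/\binom{|Z|}2=\frac{36}{i(j-i)} .
\]
Summing over $i,j,l$ gives $\mathbb ET=O(p\log^2p)$.
\end{proof}

\begin{lemma}\label{lem:report}
Let $C\subseteq X$, and let $Q$ be disjoint from $Y\cup S(x_0,k)$. The $t$ pairs
$(x,v)\in C\times Q$ with $N[v]\cap S(x,k)=\varnothing$ can be listed in expected time
$\OO\bigl(|Q|+t+\sum_{x\in C}(1+|D(x,k)|)\bigr)$.
\end{lemma}
\begin{proof}
Split $C$ into $O(\log n)$ groups within which $1+|D(x,k)|$ varies by a factor of at most two.
Build a balanced binary tree on each group and send all of $Q$ to its root. A pair in $C\times Q$
is irregular exactly when $v\in D(x,k)$, so we can list the irregular pairs in advance. None of
them is to be reported.

Suppose that $v$ arrives at a node. If a source below the node forms an irregular pair with $v$,
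pass $v$ to the children. Apply Lemma~\ref{lem:farthest} to all other queries at the node, and pass
on those that it finds. At a leaf, report those that it finds. A query is passed on only from
ancestors of its irregular or reported leaves. Summing the bound of Lemma~\ref{lem:farthest} over
the nodes gives the claim.
\end{proof}

\subsection{Implementation of the Ball Growing Step}

\paragraph{Classes of similar sources.}
Let $s=\lceil n^{1/4}\rceil$. Draw $s$ independent uniform pairs $(v,k)$ from
$V\times\{k_0,\dots,4\Delta\}$. For each pair, run BFS from $v$ and from the representative $c_P$ of
its piece. Record for every source $x$ whether $g(x,v)\le k$ and whether $g(x,c_P)\le-16\Delta$.
Sources with the same $2s$ answers form a \emph{class}. The answers are the trace of
$(x,\alpha(x))$ on at most $2s$ sites, so Lemma~\ref{lem:cubic} shows that there are $O(s^3)$
classes.

A union bound over pairs of sources shows that, with probability at least $1-n^{-10}$, any two
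sources $x,x_0$ in a common class satisfy
\begin{equation}\label{eq:close}
\sum_{k=k_0}^{4\Delta}|B(x,k)\sd B(x_0,k)|=\OO(\Delta n/s),\qquad |I(x)\sd I(x_0)|=\OO(n/s).
\end{equation}
These bounds imply $\sum_k|D(x,k)|=\OO(\Delta n/s)$. They are used only for the running time, which
is polynomial even when they fail.

\paragraph{Growing the balls of one class.}
Choose a reference $x_0$ in the class and run BFS from it. As $k$ increases, maintain
nearest-neighbor structures for $S(x_0,k)$ and for $V\setminus(Y\cup S(x_0,k+1))$. This takes
$\OO(n)$ time in total. Put
\[
W_k=S(x_0,k+1)\setminus\bigl(Y\cup S(x_0,k)\bigr).
\]
The sets $W_k$ are pairwise disjoint.

For each $x$ in the class, the first list is $D(x,k_0)=I(x)\sd I(x_0)$. We obtain it by comparing
the tries of $B(x,-16\Delta)\cap Y$ and $B(x_0,-16\Delta)\cap Y$ and taking the pieces whose
representatives differ. To obtain $D(x,k+1)$, we generate three lists of candidates.
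\begin{enumerate}
\item The vertex $x$, and the vertices of $D(x,k_0)$, of $D(x,k)$, and of
$Y\cap(B(x,k+1)\sd B(x_0,k+1))$. The last set is listed from the tries.
\item The vertices outside $Y\cup S(x_0,k+1)$ that meet a disk of $S(x,k)\setminus S(x_0,k)$. We
find and delete them one at a time in the second nearest-neighbor structure, and then reinsert
them.
\item The vertices $v\in W_k$ with $N[v]\cap S(x,k)=\varnothing$. Lemma~\ref{lem:report} finds them
for the whole class at once.
\end{enumerate}
We then change the first structure to $S(x,k)$, test each candidate $v$ for membership in
$S(x,k+1)$, and change the structure back. For $v\in Y$ the test is a lookup in the data of
Lemma~\ref{lem:boundary}. For $v\notin Y$ it is one nearest-neighbor query, by~\eqref{eq:rec},
together with the check $g(x,x)\le k+1$ if $v=x$.

\paragraph{Correctness.}
Suppose that $v\in D(x,k+1)$ is not in list 1. Then its piece has the same status for $x$ and
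$x_0$. If $v$ were in $Y$, it would therefore lie in $B(x,k+1)\sd B(x_0,k+1)$, and so in list 1.
Thus $v\notin Y\cup\{x\}$. There are two cases.
\begin{itemize}
\item If $v\in S(x,k+1)\setminus S(x_0,k+1)$, then by~\eqref{eq:rec} the set $N[v]$ meets $S(x,k)$
but not $S(x_0,k)$. So $v$ is in list 2.
\item If $v\in S(x_0,k+1)\setminus S(x,k+1)$, then $N[v]\cap S(x,k)=\varnothing$. Since
$v\notin D(x,k)$, we also have $v\notin S(x_0,k)$. So $v$ is in list 3.
\end{itemize}

\subsection{Analysis}

By~\eqref{eq:rec}, every vertex other than $x$ in lists 2 and 3 belongs to $D(x,k+1)$. Also
$\sum_k|W_k|\le n$. So by~\eqref{eq:close}, a class $C$ costs $\OO(n+|C|\Delta n/s)$ expected time.
Within the same time we build the tries of the sets $S(x_0,k)$ by insertions, and derive those of
$S(x,k)$ by applying the lists $D(x,k)$. Since $|X|\Delta=\OO(n)$, Step 3 takes expected time
\[
\OO\bigl(s^3n+n^2/s\bigr)=\OO(n^{7/4})
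\]
at each scale. Step 2 takes $\OO(n^{5/3})$, by Lemmas~\ref{lem:boundary} and~\ref{lem:cubic}.

\begin{theorem}\label{thm:disks}
All eccentricities of the intersection graph of $n$ disks, or of $n$ axis-aligned squares, can be
computed in $\OO(n^{7/4})$ expected time.
\end{theorem}

Theorems~\ref{thm:sparse} and~\ref{thm:disks} together prove Theorem~\ref{thm:main}.

\section{Conclusion and Open Questions}

For explicit graphs of bounded VC-dimension, a large diameter now costs only polylogarithmic
factors. The geometric bound is less conclusive.
\begin{itemize}
\item Theorem~\ref{thm:sparse} and Lemma~\ref{lem:cubic} give $\OO(mn^{2/3})$ time for a disk graph
with $m$ edges, even without its disks. This suggests $\OO(n^{5/3})$ as the target for all disk
graphs, and we do not reach it. The loss comes from the factor $h$ in Lemma~\ref{lem:farthest}. Can
two balls be compared without reading their symmetric difference?
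\item Does Theorem~\ref{thm:disks} extend to pseudo-disks of constant complexity? Our proofs use
that the objects are homothetic.
\item We prove no lower bounds. Is the exponent $1-1/d$ optimal under a standard hypothesis?
\end{itemize}

\appendix

\section{Planarity Lemma}\label{app:planar}

A \emph{spoke} $(z,q)$ is the segment from the center of a disk $z$ to a point $q\in z$. The disk
need not belong to the input. This appendix works for any norm.

\begin{lemma}\label{lem:spoke}
Spokes $(z,q)$ and $(z',q')$ are disjoint in each of the following cases:
\begin{enumerate}
\item[(a)] $\delta_z(q)<\delta_{z'}(q)$ and $\delta_{z'}(q')<\delta_z(q')$;
\item[(b)] the norm is strictly convex, $q\notin\inn z'$, $q'\notin\inn z$, $q\ne q'$, and
$z\ne z'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that they share a point $y$. Add the inequalities
$\|q-o_{z'}\|\le\|q-y\|+\|y-o_{z'}\|$ and $\|q'-o_z\|\le\|q'-y\|+\|y-o_z\|$ to get
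\[
\delta_{z'}(q)+\delta_z(q')\le\delta_z(q)+\delta_{z'}(q').
\]
This contradicts (a). In case (b), the terms on the left are nonnegative and those on the right are
nonpositive. So $q$ and $q'$ lie on both boundaries, and both triangle inequalities are tight. By
strict convexity, $y$ lies on all four segments from a center to $q$ or $q'$. If $y$ differs from
one of the centers, then $q$ and $q'$ lie on one ray from that center, so $q=q'$. Otherwise the
disks are concentric, so $z=z'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:planar}]
For sites $a,b$, call $(z,q)$ an \emph{$(a,b)$-spoke} of level $t$ if
\begin{itemize}
\item $z$ is contained in an input disk $u$ with $\ell_a(u)\le t$;
\item $z\cap U_b^{t-1}=\varnothing$; and
\item $q\in U_a^{t-1}$ or $\delta_z(q)<\phi_b^t(q)$.
\end{itemize}
Such a spoke is disjoint from every $(b,a)$-spoke $(z',q')$. Indeed, if their levels differ, the
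first two conditions give $z\cap z'=\varnothing$. Suppose that both have level $t$. If
$q\in U_a^{t-1}$, then $q\notin z'$, so $\delta_z(q)\le0<\delta_{z'}(q)$. Otherwise
$\delta_z(q)<\phi_b^t(q)\le\delta_{z'}(q)$, because $z'\subseteq u'$ implies
$\delta_{u'}\le\delta_{z'}$. The same argument applies to $q'$, and Lemma~\ref{lem:spoke}(a) gives
disjointness.

\emph{Legs.} Suppose that the probe $(v,r,\lambda)$ does not miss $a$. Choose $u_0\in V$ with
$\ell_a(u_0)\le r$ and $\delta_{u_0}(o_v)\le\lambda$. Choose a shortest path $u_0,u_1,\dots$ to the
root $s_a$, and points $q_j\in u_{j-1}\cap u_j$. The \emph{leg} to $a$ is the polygonal path
\[
o_v,\ o_{u_0},\ q_1,\ o_{u_1},\ \dots,\ o_{s_a}.
\]
We claim that it is a union of $(a,b)$-spokes for every site $b$ that the probe misses.

Put $t_j=\ell_a(u_j)=t_0-j$. As $b$ is missed, $\ell_b(u_0)>r\ge t_0$. Hence $\ell_b(u_j)>t_j$, and
$u_j\cap U_b^{t_j-1}=\varnothing$ for all $j$. The spoke $(u_j,q_{j+1})$ qualifies at level $t_j$
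because $q_{j+1}\in U_a^{t_j-1}$. For $j\ge1$, so does $(u_j,q_j)$, because $q_j\in u_{j-1}$ lies
outside $U_b^{t_j}$.

It remains to check the first segment. If $o_v\in u_0$, it is the spoke $(u_0,o_v)$, and
$\delta_{u_0}(o_v)\le\lambda<\phi_b^r(o_v)\le\phi_b^{t_0}(o_v)$. Otherwise let $q_0$ be the point
where it meets $\partial u_0$, and let $z$ be the disk with center $o_v$ and radius
$\delta_{u_0}(o_v)$. Then $z\subseteq v$, $\ell_a(v)\le r+1$, $z\cap U_b^r=\varnothing$, and
$q_0\in z\cap U_a^r$. So $(z,q_0)$ qualifies at level $r+1$, and $(u_0,q_0)$ at level $t_0$.

\emph{Drawing.} For each edge $e$ of $H(F)$ fix a witnessing probe, with legs $\gamma_e(c)$ to the
sites $c\in F\setminus e$. If $e=ab$ and $e'=a'b'$ have no common endpoint, we have shown that
\begin{equation}\label{eq:disjoint}
\bigl(\gamma_e(a')\cup\gamma_e(b')\bigr)\cap\bigl(\gamma_{e'}(a)\cup\gamma_{e'}(b)\bigr)=\varnothing .
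\end{equation}
This survives small perturbations. So we may assume that the legs to each site $c$ end at a common
point $p_c$, that these points are distinct, and that no leg meets them otherwise.

Draw each edge $e=ab$ as a curve $\sigma_e$ from $p_a$ to $p_b$, in general position, that crosses
each leg $\gamma_e(c)$ an even number of times. This is possible: pushing a thin finger of
$\sigma_e$ over $p_c$ changes the parity for $\gamma_e(c)$ and for no other leg of this probe.

The closed curves $\sigma_e\cup\gamma_{e'}(a)\cup\gamma_{e'}(b)$ and
$\sigma_{e'}\cup\gamma_e(a')\cup\gamma_e(b')$ cross an even number of times.
By~\eqref{eq:disjoint} and the choice of the drawing, so do $\sigma_e$ and $\sigma_{e'}$. The strong
Hanani--Tutte theorem~\cite{Tut70} states that a graph is planar if it has a drawing in which any
two edges without a common endpoint cross evenly.
\end{proof}

\section{Shatter Function Lemma}\label{app:cubic}

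We prove Lemma~\ref{lem:cubic}. Let $F$ be a set of $h$ sites. We assign a pivot site to each trace
and show that each pivot receives $O(h^2)$ traces.

\paragraph{Normalization.}
Enlarge the disks slightly, so that intersecting disks have overlapping interiors. The graph is now
stable under small changes of the disks and of the norm. Add a copy of $s_a$ for each site $a$ and
use it as the new root. This changes the traces of $(v,r)$ only when $v$ is an old root, and the old
roots account for at most $h(h+1)$ traces. After a perturbation we may thus assume that the roots
are distinct, that the norm is smooth and strictly convex, and that no two disks are equal or
tangent. Number the input disks.

\subsection{Chains and Pivots}

Let $a$ be a site, $u_0$ an input disk, $t_0=\ell_a(u_0)$, and $y_0\in u_0\setminus U_a^{t_0-1}$.
The \emph{chain} of $a$ from $(y_0,u_0)$ is defined as follows, with $t_j=t_0-j$.
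\begin{itemize}
\item If $u_j=s_a$, put $z_j=u_j$ and $\lambda_j=1$, and stop.
\item Otherwise let $\lambda_j\ge0$ be the least factor for which the disk
$z_j=y_j+\lambda_j(u_j-y_j)$ meets $U_a^{t_j-1}$. Let $u_{j+1}$ be the lowest-numbered input disk of
$a$-level at most $t_j-1$ that touches $z_j$, and let $y_{j+1}$ be the point of contact.
\end{itemize}
By induction, $z_j\subseteq u_j$ and $\ell_a(u_j)=t_j$. In the second case $0<\lambda_j<1$. The
upper bound holds because $u_j$ overlaps its predecessor on a shortest path from $s_a$. The lower
bound holds because $y_j\notin U_a^{t_j-1}$; for $j\ge1$ this follows from $y_j\in u_{j-1}$. The
\emph{key} of the chain is the sequence $(\lambda_0,u_1,\lambda_1,u_2,\dots,1)$.

A \emph{start} is a triple $(p,w,r)$, where $w\in V$, $r\in\mathbb Z$, and $p\in w$ lies on no input
boundary. A site $a$ is \emph{early} if $p\in U_a^{r-1}$, \emph{late} if $\ell_a(w)>r$, and
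\emph{middle} otherwise. No site is both early and late. A middle site has $\ell_a(w)=r$, so it has
a chain from $(p,w)$.

The start defines a total order $\prec$ on $F$. The early sites come first, then the middle sites
in lexicographic order of their keys, then the late sites. Keys are distinct because roots are
distinct. The order among early sites, and among late sites, is arbitrary.

\begin{claim}
Every trace $T\ne F$ equals $\{a:a\prec c\}$ or $\{a:a\preceq c\}$ for some start and some middle
site $c$, called the \emph{pivot}. The point $p$ can be chosen freely in a nonempty open set.
\end{claim}
\begin{proof}
Let $T$ be the trace of $(v,r)$, and take any $p\in v$ on no boundary. For the start $(p,v,r)$, the
set $T$ consists of the early and middle sites. If there is a middle site, let $c$ be the last one.

Otherwise $T=\{a:p\in U_a^{r-1}\}$. Let $r'\ge r$ be least such that $p\in U_b^{r'}$ for some
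$b\notin T$, and take $w\ni p$ with $\ell_b(w)=r'$. For the start $(p,w,r')$, the early sites are
exactly $T$, and $b$ is middle. Let $c$ be the first middle site.
\end{proof}

Choose one start for each trace. If $w=s_c$, then $c$ is the last middle site and
$\{a:a\preceq c\}$ is the trace of $(s_c,-\omega_c)$. At most $2h$ traces arise in this way, and we
discard them.

\subsection{Legs}

Fix a start with pivot $c$, and let $z^*$ be the disk $z_0$ of the chain of $c$. For each
$a\preceq c$ we define a polygonal \emph{leg} $\gamma(a)$.
\begin{itemize}
\item If $a$ is middle, use its chain from $(p,w)$. Its first factor is at most that of $c$, so
$y_1\in z^*$. The leg is $o_{z^*},y_1,o_{z_1},y_2,\dots,o_{s_a}$.
\item If $a$ is early, let $u_0$ be a disk of least $a$-level containing $p$, and use the chain of
$a$ from $(p,u_0)$. The leg is $o_{z^*},p,o_{z_0},y_1,o_{z_1},\dots,o_{s_a}$.
\end{itemize}
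Each leg is a sequence of spokes.

\begin{claim}\label{cl:safe}
Let $a\preceq c\preceq b$. For each spoke $(z,q)$ of $\gamma(a)$ there is a level $t$ with
\[
z\subseteq U_a^t,\qquad (\inn z)\cap U_b^{t-1}=\varnothing,\qquad
\text{and}\qquad q\in U_a^{t-1}\ \text{ or }\ q\notin\inn U_b^t .
\]
\end{claim}
\begin{proof}
For the first spoke take $t=r$. We have $z^*\subseteq w\subseteq U_a^r$, and the endpoint lies in
$U_a^{r-1}$. The interior of $z^*$ avoids $U_b^{r-1}$, because $b$ is late or its first factor is at
least that of $c$.

Next we show that every disk of the chain of $a$ satisfies
\begin{equation}\label{eq:avoid}
(\inn z_j)\cap U_b^{t_j-1}=\varnothing .
\end{equation}
If $\ell_b(u_j)>t_j$, then~\eqref{eq:avoid} holds, and the inequality persists for all later $j$.
This happens already at $j=0$ if $a$ is early or $b$ is late.

Otherwise both sites are middle, and both chains begin at $(p,w)$. Suppose that they agree up to
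$(y_j,u_j)$. Since $a\preceq b$, the next factor of $a$ is at most that of $b$, which
gives~\eqref{eq:avoid} for $j$. If the chain of $a$ continues and $\ell_b(u_{j+1})\le t_{j+1}$, then
$u_{j+1}$ is available to $b$ at the same factor. As $a\preceq b$, the site $b$ chooses it too. So
either the chains agree for one more step or the previous case applies. This
proves~\eqref{eq:avoid}.

Give the spokes of $z_j$ the level $t_j$. For $(z_j,y_{j+1})$ we have $y_{j+1}\in U_a^{t_j-1}$. For
$(z_j,y_j)$ with $j\ge1$, we have $y_j\in z_{j-1}$, so \eqref{eq:avoid} for $j-1$ gives
$y_j\notin\inn U_b^{t_j}$. For the spoke $(z_0,p)$ of an early site, we have
$p\notin U_b^{r-1}\supseteq U_b^{t_0}$.
\end{proof}

\begin{claim}\label{cl:generic}
The points $p$ can be chosen so that chains of different starts share no point $y_j$, and share no
disk $z_j$ other than a common root.
\end{claim}
\begin{proof}
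Consider a step of a chain. Let $y^*$ be the unique point of $\partial u_j$ whose outer normal is
opposite to that of $u_{j+1}$ at $y_{j+1}$. Tangency gives $y_{j+1}=y_j+\lambda_j(y^*-y_j)$. Here
$y^*\ne y_{j+1}$, because $\lambda_j<1$ and $y_j\ne y_{j+1}$. So $y_j$ lies on a line determined by
$(u_j,u_{j+1},y_{j+1})$. For $j\ge1$ we also have $y_j\in\partial u_j$, which leaves at most two
choices. Chains have at most $|V|$ steps. Hence the points $p$ from which some chain reaches a
given contact point lie on finitely many lines.

Choose the points $p$ one at a time, all distinct. Let $Z$ be the finite set of points at which a
disk $z_j$ of an earlier start is externally tangent to an input disk. Choose the next $p$ so that
none of its chains has a contact point in $Z$. Then all its contact points are new, and so are all
its disks with $\lambda_j<1$. Those disks are not input disks, since they are tangent to one.
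Finally, no point $p$ is a contact point, since it lies on no input boundary.
\end{proof}

Consider two starts with the same pivot $c$. Suppose that $a\preceq c\preceq b$ in the first and
$b\preceq c\preceq a$ in the second. Take a spoke $(z,q)$ of the first start's leg to $a$, and a
spoke $(z',q')$ of the second start's leg to $b$. Then $q\notin\inn z'$ and $q'\notin\inn z$.
Indeed, if the levels in Claim~\ref{cl:safe} differ, the two disks have disjoint interiors. If both
levels are $t$, then $\inn z'$ avoids $U_a^{t-1}$ and lies in $\inn U_b^t$, so it does not contain
$q$; the case of $q'$ is symmetric. Lemma~\ref{lem:spoke}(b) and Claim~\ref{cl:generic} now give:
\begin{quote}
$(*)$\quad The two spokes are disjoint, unless $a=b=c$ and both are last on their legs. In that
case they are distinct radii of $s_c$ and share only its center.
\end{quote}

\subsection{Counting}

Fix $c$. List the starts with pivot $c$ in the angular order in which their legs $\gamma(c)$ reach
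$o_{s_c}$. Let $T_1,\dots,T_N$ be the corresponding sets $\{a:a\prec c\}$.

We claim that no two sites $a,b$ alternate. That is, there are no four starts, in this order, such
that the first and third sets contain $a$ but not $b$, while the second and fourth contain $b$ but
not $a$. Otherwise number these starts $1,\dots,4$ and consider the closed polygonal curves
\[
\gamma_1(c)\cup\gamma_1(a)\cup\gamma_3(a)\cup\gamma_3(c)
\qquad\text{and}\qquad
\gamma_2(c)\cup\gamma_2(b)\cup\gamma_4(b)\cup\gamma_4(c).
\]
Statement $(*)$ applies to every leg of the first curve paired with every leg of the second. So the
curves meet only at $o_{s_c}$, and each passes through this point once. They cross there, because
the four radii alternate. But two closed curves in the plane cannot cross exactly once.

For each $j$, sort the sites in decreasing lexicographic order of their membership vectors in
$T_j,T_{j+1},\dots,T_N$, breaking ties in a fixed way. Then $T_j$ is a prefix of the $j$th order.
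Since no two sites alternate, each pair changes its relative order at most three times. We can pass
from one order to the next by adjacent transpositions of the inverted pairs, and each transposition
changes one prefix set. So there are at most $h+1+3\binom h2$ distinct sets $T_j$.

Each set $T_j$ accounts for at most the two traces $T_j$ and $T_j\cup\{c\}$. Summing over the $h$
pivots gives $O(h^3)$ traces, which proves Lemma~\ref{lem:cubic}. \qed

\section{Geometric Data Structure}\label{app:ds}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Every disk of $S^*$ other than $f(v)$ is strictly farther from $o_v$ than $f(v)$ is. So $v$ is
exposed if and only if $f(v)\in S\sd S^*$ and $f(v)$ is the disk of $S\sd S^*$ nearest to $o_v$.

We compute the additively weighted Voronoi diagram of $S\sd S^*$, that is, the minimization diagram
of the functions $\delta_u$. It has linear size and takes near-linear time to build; see
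\cite{For87} for $L_2$ and \cite[Appendix~C.2]{CCG25} for $L_\infty$. For each $u\in S\sd S^*$ we
then search its cell for points of the set $Q(u)=\{o_v:v\in Q,\ f(v)=u\}$. By the perturbation of
the radii, no center is equidistant from two disks. Each set $Q(u)$ is preprocessed separately.

\emph{Squares.} The edges of the diagram are horizontal, vertical, or diagonal. Cut the cells into
a linear number of trapezoids by vertical segments. Each trapezoid is an orthogonal range in the
four coordinates $q_1$, $q_2$, $q_1+q_2$, $q_1-q_2$ of a point $q=(q_1,q_2)$. A dynamic range tree
on $Q(u)$ finds a point in such a range, or deletes a point, in $\OO(1)$ time.

\emph{Euclidean disks.} Along a ray from $o_u$, each function $\delta_{u'}-\delta_u$ is
nonincreasing. So a nonempty cell is star-shaped around $o_u$. Draw rays from $o_u$ through the
vertices of the cell and in the asymptotic directions of its unbounded edges. Over all cells this
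gives a linear number of wedges. Each wedge either lies in the cell, or meets it in the region
$\delta_u\le\delta_{u'}$ for a single Voronoi neighbor $u'$.

Put $\tau=\rho_{u'}-\rho_u$. Voronoi neighbors are not nested, so $|\tau|<\|o_u-o_{u'}\|$. Hence
$\|q-o_{u'}\|>-(\|q-o_u\|+\tau)$ for all $q$, and therefore
\[
\delta_u(q)<\delta_{u'}(q)\iff\|q-o_{u'}\|^2>\bigl(\|q-o_u\|+\tau\bigr)^2 .
\]
The quadratic terms cancel. What remains is a linear inequality in the lifted point
$(q,\|q-o_u\|)\in\mathbb R^3$.

Store $Q(u)$ in a balanced tree ordered by angle around $o_u$, giving an arbitrary angle to $o_u$
itself. At each node keep the lifted points in Chan's dynamic convex hull structure~\cite{Cha10},
which supports extreme-point queries and updates in polylogarithmic expected amortized time. A
wedge corresponds to $O(\log n)$ nodes. At each of them, one extreme-point query finds a point
satisfying the inequality or shows that there is none. To report all exposed members, delete each
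point found and repeat.
\end{proof}

\end{document}
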